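# Finitely presented groups with a fixed point on every finite-dimensional acyclic space

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 2009, Arzhantseva, Bridson, Januszkiewicz, Leary, Minasyan and Świątkowski constructed infinite finitely generated groups that fix a point whenever they act on a finite-dimensional mod-$p$ acyclic space. They left open whether a finitely presented example exists. We prove that Thompson's group $V$ is one. More strongly, whenever $V$ acts on a finite-dimensional paracompact space with finite mod-$p$ cohomology, the inclusion of the fixed set induces an isomorphism in mod-$p$ cohomology. The same holds for every finitely generated alternating full group with infinite orbits, and for a finitely presented Kazhdan group containing all finitely presented groups. The proof iterates Farb's method of applying Helly's theorem to generating subgroups.

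## 1. Introduction

All spaces are paracompact Hausdorff. This is the usual setting of Smith theory, and it includes metric spaces and CW complexes. Dimension means covering dimension, cohomology is Čech cohomology, and actions are by arbitrary homeomorphisms.

### The problem and previous results

Kropholler asked whether a countably infinite group can have a fixed point on every finite-dimensional contractible CW complex on which it acts. Groups with this property are called *Smith groups*. The best previous results are the following.

* Arzhantseva, Bridson, Januszkiewicz, Leary, Minasyan and Świątkowski [ABJ, Theorem 1.1] constructed infinite finitely generated groups with a fixed point on every finite-dimensional space that is mod-$p$ acyclic for some prime $p$. Their groups can be simple, have property (T), and contain a given countable group. They write: "We know of no finitely presented group enjoying the fixed point property described in Theorem 1.1."
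* Fournier-Facio and Sun [FS] constructed finitely generated torsion-free Smith groups. Petrosyan [Pe] constructed finitely generated torsion-free groups $G$ with a fixed point on every finite-dimensional $G$-CW complex with finite rational Betti numbers.

All these groups are limits of infinite sequences of small cancellation quotients.

The known results for finitely presented groups need geometric hypotheses. There are finitely presented groups that cannot act nontrivially on acyclic *manifolds* [ABJ, ChK]. Thompson's group $V$ fixes a point on finite-dimensional CAT(0) cube complexes [Ge], and in semisimple actions on finite-dimensional complete CAT(0) spaces [Ka]. See [HIJKW] for isometric actions of amenable and torsion groups on such spaces.

### New results

**Definition.** A group $G$ has the *strong Smith property* if, for every prime $p$ and every action of $G$ on a finite-dimensional space $X$ with $\dim H^*(X;\mathbb F_p)<\infty$, restriction
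$$H^*(X;\mathbb F_p)\longrightarrow H^*(X^G;\mathbb F_p)$$
is an isomorphism.

In particular $X^G\neq\emptyset$ if $X\ne\emptyset$, and $X^G$ is mod-$p$ acyclic if $X$ is. So $G$ fixes a point on every finite-dimensional contractible complex, every finite-dimensional CAT(0) space, and every nonempty compact finite-dimensional ANR.

Let a group $\Gamma$ act on a compact totally disconnected space $Z$. Nekrashevych's *alternating full group* $A(\Gamma,Z)$ [N1] is generated by the following homeomorphisms of order three. Take a clopen set $U$ and $g_1,g_2,g_3\in\Gamma$ with the $g_iU$ disjoint. Send $g_1z\mapsto g_2z\mapsto g_3z\mapsto g_1z$ for $z\in U$, and fix all other points.

**Theorem A.** *If all $\Gamma$-orbits in $Z$ are infinite and $A(\Gamma,Z)$ is finitely generated, then $A(\Gamma,Z)$ has the strong Smith property. In particular, the infinite finitely presented simple group $V$ has the strong Smith property.*

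The second sentence follows from the first. Indeed $A(V,\{0,1\}^{\mathbb N})$ is a nontrivial normal subgroup of $V$, and $V$ is finitely presented and simple [CFP]. This settles the finite presentation problem of [ABJ].

Theorem A also applies to the following alternating full groups:

* the finitely presented simple Brin–Thompson groups $nV$ [Brin, HM], including those shown to be Kazhdan in [FSS];
* the simple amenable groups of Matui and Juschenko–Monod [Ma, JM];
* Nekrashevych's simple torsion groups of intermediate growth [N2];
* the finitely presented simple amenable group of the preprint [OA].

We also obtain a finitely presented version of the embedding theorem of [ABJ].

**Theorem B.** *There is a finitely presented group with property (T) and the strong Smith property that contains a copy of every finitely presented group.*

The third theorem concerns classical groups. Here $\mathrm{SAut}(F_n)$ is the index-two subgroup of $\mathrm{Aut}(F_n)$ generated by the Nielsen transvections, and $\mathrm{EL}_n(R)$ is the group generated by the elementary matrices.

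**Theorem C.** *Given a prime $p$ and integers $d,B$, there is $n_0$ with the following property. Let $n\ge n_0$, and let $G$ be $\mathrm{Alt}(n)$, $\mathrm{SAut}(F_n)$, or $\mathrm{EL}_n(R)$ for a finitely generated unital ring $R$. If $G$ acts on a space $X$ with $\dim X\le d$ and $\dim H^*(X;\mathbb F_p)\le B$, then $H^*(X;\mathbb F_p)\to H^*(X^G;\mathbb F_p)$ is an isomorphism.*

For isometric actions on CAT(0) spaces, Farb [Fa] and Bridson [Bri] prove fixed point theorems with dimension bounds linear in $n$. Our bound is much worse, but it needs no metric.

Our groups contain torsion and our hypotheses are mod $p$, so we do not recover the torsion-free or rational statements of [FS, Pe].

### Method

The key idea is Farb's [Fa]. Generate a group by subgroups so that any $d+1$ of them have a common fixed point, and apply Helly's theorem in dimension $d$. The authors of [ABJ] combined this with Smith theory, building a different hyperbolic group for each $d$ and $p$.

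We need one group that works for all $d$ and $p$. We obtain it by applying the Helly argument repeatedly, each conclusion serving as the next hypothesis. We pass from certain $p$-groups to large alternating groups, then to full groups and wreath products, and finally to the groups of Theorems B and C. Section 2 supplies the starting point for spaces that are not acyclic.

## 2. Smith theory for diagonal subgroups

Fix a prime $p$. All cohomology has coefficients in $\mathbb F_p$. Put
$$\beta(X)=\sum_{i\ge0}(i+1)\dim H^i(X).$$
Let $\mathcal X(d,b)$ be the class of spaces, possibly empty, with $\dim X\le d$ and $\beta(X)\le b$. Every finite-dimensional space with finite cohomology lies in some $\mathcal X(d,b)$.

We use three classical facts. In each, $\dim X\le d$ and $Y\subseteq X$ is closed.

**(F1)** We have $\dim Y\le d$, and $H^q(X,Y)=0$ for $q>d$. The exact sequences of triples and the relative Mayer–Vietoris sequences hold for closed subsets. See [Sp, Chapter 6].

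**(F2)** (Smith, Floyd; [Bre, §III.7].) Let a group $C$ of order $p$ act on $(X,Y)$. There are graded vector spaces $S_0^*,S_1^*$, the Smith special cohomology groups, with exact sequences for $\epsilon=0,1$:
$$\cdots\to S_\epsilon^q\to H^q(X,Y)\to S^q_{1-\epsilon}\oplus H^q(X^C,Y^C)\to S_\epsilon^{q+1}\to\cdots.$$
The map to $H^q(X^C,Y^C)$ is restriction. For every $n\ge0$,
$$\dim S^n_\epsilon+\sum_{q\ge n}\dim H^q(X^C,Y^C)\le\sum_{q\ge n}\dim H^q(X,Y).$$

**(F3)** Let a finite group $E$ act on $(X,Y)$, freely on $X\setminus Y$. There is a spectral sequence
$$H^i(E;H^j(X,Y))\Rightarrow H^{i+j}(X/E,Y/E)$$
[Bre, §VII.1]. Its abutment vanishes in degrees greater than $d$, because $\dim X/E=\dim X$ [Pea, Proposition 9.2.16].

**Lemma 2.1.** *Let $P\le Q$ be finite $p$-groups, and let $Q$ act on $X\in\mathcal X(d,b)$.*

1. *We have $\beta(X^Q)\le\beta(X^P)\le\beta(X)$. Moreover $\beta(X^Q)=\beta(X^P)$ if and only if $H^*(X^P,X^Q)=0$.*
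2. *If $P'\le Q$ commutes with $P$ and $H^*(X,X^P)=H^*(X,X^{P'})=0$, then $H^*(X,X^{PP'})=0$.*

*Proof.* (1) A subnormal series from $P$ to $Q$ with quotients of order $p$ reduces the claim to $P=1$ and $|Q|=p$. Summing the inequality in (F2) over $n\ge 0$, with $Y=\emptyset$, gives
$$\dim S_\epsilon^*+\beta(X^Q)\le\beta(X).$$
If $\beta(X^Q)=\beta(X)$, both special groups vanish, so restriction is an isomorphism. The converse is clear.

(2) Apply the inequality in (F2) to the pair $(X,X^P)$, successively along a composition series of $P'$. This gives $H^*(X^{P'},X^{PP'})=0$. Now use the exact sequence of the triple $(X,X^{P'},X^{PP'})$. ∎

The next lemma is a rank bound of the kind proved by Mann and Su [MS].

**Lemma 2.2.** *In (F3), suppose that $E$ is an elementary abelian $p$-group and $0<\dim H^*(X,Y)\le B$. Then $\operatorname{rank}E\le B^2+B(d+1)$.*

*Proof.* The kernel $E_0$ of the action on $H^*(X,Y)$ has index at most $p^{B^2}$. Let $s$ be its rank; we may assume $s\ge1$. The numbers $a_i=\dim H^i(E_0)=\binom{s+i-1}{i}$ are nondecreasing in $i$.

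Consider the spectral sequence for $E_0$, and let $j$ be its lowest nonzero row. The term in position $(d+1,j)$ has dimension at least $a_{d+1}$. It supports no nonzero differential and does not survive. The differentials entering it come from distinct rows, in columns at most $d$. Hence $a_{d+1}\le Ba_d$, which says $(s+d)/(d+1)\le B$. ∎

For an elementary abelian $p$-group $E$ acting on $X\in\mathcal X(d,b)$, put
$$E_X=\{c\in E: H^*(X,X^c)=0\}.$$
By Lemma 2.1, $E_X$ is a subgroup and $H^*(X,X^{E_X})=0$.

**Lemma 2.3.** *There is $r=r(p,d,b)\ge1$ such that $E_X$ always has codimension at most $r$ in $E$.*

*Proof.* Induct on $b$. If $b=0$, then $X$ is empty and $E_X=E$. In general, replace $E$ by a complement of $E_X$. We must then bound the rank of $E$, assuming $E_X=1\neq E$.

Choose $c\ne1$ in $E$ for which $m=\beta(X^c)$ is maximal. Then $m<\beta(X)$. By induction, $F=E_{X^c}$ has codimension at most $r(p,d,b-1)$ in $E$. It contains $c$, so $\beta(X^F)=m$.

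If $1\ne a\in A\le F$, then
$$m=\beta(X^F)\le\beta(X^A)\le\beta(X^a)\le m.$$
Thus $H^*(X^A,X^F)=0$ for every nontrivial $A\le F$. These sets $X^A$ form a finite family closed under intersection. By Mayer–Vietoris and induction, their union $Y$ satisfies $H^*(Y,X^F)=0$.

Hence $H^*(X,Y)\cong H^*(X,X^F)$. This space has dimension at most $2b$, and it is nonzero because $m<\beta(X)$. Since $F$ acts freely on $X\setminus Y$, Lemma 2.2 bounds the rank of $F$, and therefore that of $E$. ∎

**Proposition 2.4.** *Let $P$ have order $p^e$, and let $T=(\mathbb Z/p)^k$ with $k\ge er$. Let $\Delta\cong P$ be the subgroup of constant functions in $P\wr T=P^T\rtimes T$. For every action of $P\wr T$ on $X\in\mathcal X(d,b)$, we have $H^*(X,X^\Delta)=0$.*

*Proof.* Induct on $e$, the case $e=0$ being trivial. Choose $P'\lhd P$ of index $p$, and write $T=T'\times T''$ with $T''$ of rank $r$.

For $t\in T''$, let $P_t$ be the group of functions $T\to P$ that are constant on $T'+t$ and trivial elsewhere. Define $P_t'\le P_t$ in the same way from $P'$. The group $P'_t$ is the diagonal of a copy of $P'\wr T'$, so $H^*(X,X^{P_t'})=0$ by induction.

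Put $D=\prod_tP'_t$ and $X'=X^D$. Lemma 2.1(2) gives $H^*(X,X')=0$. The group
$$E=\Big(\prod_tP_t\Big)\Big/D\cong\mathbb F_p^{T''}$$
acts on $X'$. Its rank is $p^r>r$, so $E_{X'}\ne0$.

The group $T''$ preserves $X'$ and normalizes the action of $E$, so it preserves $E_{X'}$. Being a $p$-group, it fixes a nonzero vector there. Thus $E_{X'}$ contains the constant functions, which form the image of $\Delta$. Therefore
$$\beta(X)=\beta(X^{D\Delta})\le\beta(X^\Delta)\le\beta(X),$$
and Lemma 2.1(1) finishes the proof. ∎

## 3. A Helly lemma that can be iterated

For an action of $G$ on $X$, put
$$h^*(G)=\varinjlim_K H^*(X,X^K),$$
where $K$ runs over the finitely generated subgroups of $G$. Say that $G$ *acts invisibly* if $h^*(G)=0$. For finitely generated $G$, this means that $H^*(X)\to H^*(X^G)$ is an isomorphism. A directed union of subgroups acting invisibly acts invisibly.

**Lemma 3.1 (Helly).** *Let $G$ act on $X$, where $\dim X\le d$. Suppose that $G$ is generated by a family of subgroups $G_i$, and that any $d+1$ or fewer of them generate a subgroup acting invisibly. Then $G$ acts invisibly.*

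*Proof.* By directed unions and induction, we may assume that the family is $G_1,\dots,G_k$ with $k\ge d+2$, and that every proper subfamily generates a subgroup acting invisibly.

For finitely generated $K_i\le G_i$, put $F_i=X^{K_i}$. If $W$ is an expression in the $F_i$ using unions and intersections, let $h^*(W)$ be the direct limit of $H^*(X,W)$ over all tuples $(K_i)$. Then
$$h^*\Big(\bigcap_{i\in I}F_i\Big)=h^*(\langle G_i:i\in I\rangle).$$
Direct limits are exact, so there are Mayer–Vietoris sequences
$$\cdots\to h^q(A)\oplus h^q(B)\to h^q(A\cap B)\to h^{q+1}(A\cup B)\to\cdots.$$
In particular, if $h^*$ vanishes on the intersection of every nonempty subfamily of a finite family, then it vanishes on the union.

Put $W_j=(F_1\cup\dots\cup F_j)\cap F_{j+1}\cap\dots\cap F_k$. For $1\le j<k$ we have $W_j=A\cap B$ and $W_{j+1}=A\cup B$, where
$$A=\bigcup_{i\le j}(F_i\cap F_{j+2}\cap\dots\cap F_k),\qquad B=F_{j+1}\cap\dots\cap F_k.$$
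The expression $A$ omits $F_{j+1}$, and $B$ omits $F_1$. So $h^*(A)=h^*(B)=0$, and $h^q(W_j)\cong h^{q+1}(W_{j+1})$. For $q\ge0$, (F1) now gives
$$h^q(G)=h^q(W_1)\cong h^{q+k-1}(W_k)=0.\qquad∎$$

**From now on, fix $p,d,b$.** Call a group *invisible* if all its actions on spaces in $\mathcal X(d,b)$ are invisible. A finitely generated group has the strong Smith property exactly when it is invisible for all $p,d,b$.

Quotients and directed unions of invisible groups are invisible. So is a group generated by finitely many pairwise commuting, finitely generated, invisible subgroups. Indeed, if $A$ and $B$ are two such subgroups, then $X^A\in\mathcal X(d,b)$ and $B$ acts on $X^A$.

## 4. Large alternating groups

We will repeatedly use the following elementary fact.

$(\ast)$ *If $I$ and $I'$ are finite sets with at least three elements each, and $I\cap I'\ne\emptyset$, then $\mathrm{Alt}(I)$ and $\mathrm{Alt}(I')$ generate $\mathrm{Alt}(I\cup I')$.*

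**Proposition 4.1.** *There is $N_0\ge5$ such that $\mathrm{Alt}(N)$ is invisible for all $N\ge N_0$.*

The generators below are a nonlinear version of Farb's cycle of root subgroups. Similar generators appear in [CK], and in reversible computation as Toffoli gates.

*Proof.* Fix $m\ge1$ with $p^m\ge d+1$, and put $U=\mathbb F_p^m$. Let $n$ be large. Write points of $\Omega=U\times\mathbb F_p^n$ as $(u,x)$. For a subset $J\subseteq U$, put $Y=\Omega\setminus(J\times\{0\})$.

A *gate* is one of the following permutations of $\Omega$, each changing a single coordinate:

* **(G1)** $x_i\mapsto x_i+x_{i+1}$, or $x_i\mapsto x_i+x_{i+1}x_{i+2}$, with indices modulo $n$;
* **(G2)** $u\mapsto u+x_1u_0$, where $u_0\in U$;
* **(G3)** $x_n\mapsto x_n+f(u,x_1)$, where $f:U\times\mathbb F_p\to\mathbb F_p$ vanishes on $J\times\{0\}$.

Gates fix $J\times\{0\}$ pointwise, so we regard them as permutations of $Y$.

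**Step 1.** *If $n$ is large enough, any $d+1$ or fewer gates generate a subgroup $P\le\mathrm{Alt}(Y)$ that acts invisibly whenever $\mathrm{Alt}(Y)$ acts on a space in $\mathcal X(d,b)$.*

Arrange the coordinates $u,x_1,\dots,x_n$ around a circle. For each chosen gate, draw arrows from the coordinate it changes to the coordinates on which the increment depends. Each arrow advances by one, two or three places. A simple directed cycle therefore has at least $(n+1)/3$ distinct tails.

There are at most $d+1$ tails, so for $n\ge3(d+1)$ there is no directed cycle. We can then order the coordinates so that each chosen gate adds to a coordinate a function of earlier coordinates. The group of all such unitriangular permutations has $p$-power order. Hence $P$ is a $p$-group.

The chosen gates involve at most $3(d+1)$ of the $x_i$. So we may write
$$\Omega=\Omega_0\times T\times\mathbb F_p,\qquad\Omega_0=U\times\mathbb F_p^{3(d+1)},\qquad T=\mathbb F_p^{\,n-3d-4},$$
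with $P$ acting only on $\Omega_0$. In particular $|P|\le|\Omega_0|!$, independently of $n$.

Let $\Sigma\subseteq\Omega_0$ be the set of points moved by $P$. Then $\Sigma\times T\times\mathbb F_p\subseteq Y$. Let $P\wr T$ act on this subset through its standard action on $\Sigma\times T$, and trivially on the rest of $Y$. These permutations are even: for odd $p$ they have odd order, and for $p=2$ each consists of two copies of one permutation. The diagonal subgroup acts as $P$. For large $n$, Proposition 2.4 proves Step 1.

**Step 2.** *The gates generate $\mathrm{Alt}(Y)$.*

Let $G\le \mathrm{Alt}(Y)$ be the group they generate. For a function $f$ independent of $x_i$, write $\tau_i(f)$ for $x_i\mapsto x_i+f$. If $i\ne j$ and $f,g$ are independent of $x_i$ and $x_j$, then
$$[\tau_i(gx_j),\tau_j(f)]=\tau_i(\pm gf).\tag{1}$$

By (G1) and (1), $G$ contains all $\tau_i(x_j)$. So it contains $\mathrm{SL}_n(\mathbb F_p)$ acting on $x$. Conjugating by signed permutation matrices shows that $G$ contains $\tau_i(x_jx_l)$ and $\tau_i(\varphi(u)x_j)$, for all distinct $i,j,l$ and all $\varphi:U\to\mathbb F_p$.

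Fix $i\ne j$, and let $M$ be a monomial of positive degree in the variables $x_l$ with $l\notin\{i,j\}$. Induction on the degree, using (1) with $g=x_l$, shows that $G$ contains both $\tau_i(\varphi(u)M)$ and $\tau_j(\varphi(u)M)$. Hence $\tau_i(f)\in G$ whenever $f$ is independent of $x_i,x_j$ and vanishes on $U\times\{0\}$.

Let $e_1,\dots,e_n$ be the standard basis, and put $\omega=(0,e_5)$. Consider the affine planes $\Pi=\omega+\langle e_1,e_2\rangle$ and $\Pi'=\omega+\langle e_3,e_4\rangle$. The elements $\tau_1(1_\Pi)$ and $\tau_3(1_{\Pi'})$ lie in $G$, and their supports meet only in $\omega$. So $G$ contains a $3$-cycle on $\{\omega,\omega+e_1,\omega+e_3\}$, namely their commutator.

Consider the equivalence relation on $Y$ generated by lying in the support of a common $3$-cycle of $G$. It is $G$-invariant. Let $Q$ be the class of $\omega$. By $(\ast)$, it suffices to show $Q=Y$.

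The group $\mathrm{SL}_n(\mathbb F_p)$ is transitive on linearly independent pairs. So $Q$ contains $\{0\}\times(\mathbb F_p^n\setminus\{0\})$ and is preserved by $\mathrm{SL}_n(\mathbb F_p)$. The gates (G2) fix $\omega$, so they also preserve $Q$. It follows that $Q$ contains $U\times(\mathbb F_p^n\setminus\{0\})$.

Finally, let $u_0\notin J$. The gate $\tau_n(1_{u=u_0})$ fixes a point of $Q$, so it preserves $Q$. It sends $(u_0,0)$ to $(u_0,e_n)\in Q$. Thus $Q=Y$.

**Step 3.** By Steps 1 and 2 and Lemma 3.1, $\mathrm{Alt}(Y)$ is invisible. Put $N_0=p^{m+n}-d-1$. Varying $J$, we see that $\mathrm{Alt}(N)$ is invisible for $N_0\le N\le N_0+d+1$.

For larger $N$, apply Lemma 3.1 to the subgroups $\mathrm{Alt}(\{1,\dots,N_0\}\cup\{i\})$ with $N_0<i\le N$. ∎

## 5. Full groups and the proof of Theorem A

Let $\Gamma$ act on a compact totally disconnected space $Z$. We work with a cover of $A(\Gamma,Z)$ that remembers the elements of $\Gamma$ used, so that the argument also covers wreath products. Let $\Gamma$ act on the set $Z\times\Gamma$ by $g(z,\gamma)=(gz,g\gamma)$.

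A *tower* $T=(U;(g_i)_{i\in I})$ consists of a clopen set $U$ and finitely many $g_i\in\Gamma$, such that the *levels* $g_iU$ are disjoint. Its *height* is $|I|$, always at least $3$. Its *columns* are the sets $\{g_iz:i\in I\}$ for $z\in U$.

For clopen $U'\subseteq U$ and $\sigma\in\mathrm{Alt}(I)$, consider the permutation of $Z\times\Gamma$ that acts as $g_{\sigma(i)}g_i^{-1}$ on $g_iU'\times\Gamma$ and is the identity elsewhere. These permutations generate a group $A(T)$. It depends only on the levels and their identifications $g_jg_i^{-1}$.

Let $\widetilde A(\Gamma,Z)$ be the group generated by all the $A(T)$. It maps onto $A(\Gamma,Z)$.

We use the following notation.

* If $W$ is a clopen subset of a level of $T$, then $T|W$ is the subtower formed by the columns meeting $W$.
* If $T,T'$ are disjoint towers with levels $W$ and $gW$ respectively, then $T\cup_gT'$ is the tower consisting of all their levels, with $g$ as the identification from $W$ to $gW$.
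* A *castle* $\mathcal C$ is a finite family of towers whose levels partition $Z$. We put $A(\mathcal C)=\prod_{T\in\mathcal C}A(T)$.

The group $A(T)$ is the group of locally constant maps $U\to\mathrm{Alt}(I)$. It is a directed union of finite powers of $\mathrm{Alt}(I)$. Proposition 4.1 therefore gives:

$(\ast\ast)$ *If all towers of a castle $\mathcal C$ have height at least $N_0$, then $A(\mathcal C)$ is invisible.*

Put $N_1=2(d+1)(d+2)N_0$.

**Proposition 5.1.** *Suppose there is a castle $\mathcal C$ with all heights at least $N_1$, such that every $\Gamma$-orbit contains at least four columns of $\mathcal C$. Then $\widetilde A(\Gamma,Z)$ is invisible.*

*Proof.* For a clopen subset $W$ of a level of $T\in\mathcal C$, write $[W]=T|W$. A *link* is a pair $\lambda=(W,g)$ such that $W$ and $gW$ are clopen subsets of levels of $\mathcal C$, and $[W]$ and $[gW]$ are disjoint. Put
$$A_\lambda=A([W]\cup_g[gW]).$$

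**Step 1.** *The groups $A_\lambda$ generate $\widetilde A(\Gamma,Z)$.*

It suffices to obtain the $3$-cycle of a tower $(U;g_1,g_2,g_3)$. By compactness, it suffices to show that each $z\in U$ has a neighbourhood such that we obtain the $3$-cycle over every clopen subset $U'$ of that neighbourhood.

Choose $h\in\Gamma$ such that $hz$ lies in none of the columns of $g_1z,g_2z,g_3z$. If the neighbourhood is small enough, each $(g_iU',hg_i^{-1})$ is a link. Let $h'U'$ be a second level of $[hU']$, with $h'h^{-1}$ its identification in $\mathcal C$.

Then $(U';g_1,g_2,g_3,h,h')$ is a tower. Its $3$-cycle on $g_i,h,h'$ belongs to the $i$th link group. By $(\ast)$, these three cycles generate $\mathrm{Alt}(5)$, which contains the required cycle.

**Step 2.** *For $k\le d+1$ links $\lambda_j=(W_j,g_j)$, the group $G=\langle A(\mathcal C),A_{\lambda_1},\dots,A_{\lambda_k}\rangle$ is invisible.*

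Put $n=d+2$. Divide the levels of each tower of $\mathcal C$ into blocks $B_1,\dots,B_{2(d+1)n}$, each with at least $N_0$ levels. Each block is itself a tower.

We may replace $W_j$ by any level of $[W_j]$, and $g_jW_j$ by any level of $[g_jW_j]$, adjusting $g_j$ by the identifications. This does not change $A_{\lambda_j}$. We may therefore assume that

* $W_j$ lies in a block $D_j$ with number $(2j-1)n$;
* $g_jW_j$ lies in a block $D_j'$ with number $2jn$.

For $c\in\mathbb Z/n$, let $G_c$ be generated by the following groups:

1. $A(B_i)$, for every block of every tower;
2. $A(B_i\cup B_{i+1})$, for every tower and every pair of consecutive blocks with $i\equiv c\pmod n$;
3. $A\big((D_j|W_j)\cup_{g_j}(D'_j|g_jW_j)\big)$, for $1\le j\le k$.

By $(\ast)$, the $d+2$ groups $G_c$ generate $G$.

Let $I$ be a nonempty proper subset of $\mathbb Z/n$. In each tower, join $B_i$ to $B_{i+1}$ when the residue of $i$ lies in $I$. Call the resulting unions of consecutive blocks *segments*. Since $I$ omits a residue, a segment has at most $n$ blocks. It therefore has at most one block whose number is divisible by $n$. Consequently the $2k$ sets $W_j$ and $g_jW_j$ lie in $2k$ distinct segments, say $S_j$ and $S_j'$.

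Form a castle $\mathcal C_I$ from

* the towers $(S_j|W_j)\cup_{g_j}(S_j'|g_jW_j)$;
* the subtowers formed by the remaining columns of each $S_j$ and each $S_j'$;
* all other segments.

By $(\ast)$, $\langle G_c:c\in I\rangle=A(\mathcal C_I)$. This group is invisible by $(\ast\ast)$. Lemma 3.1 proves Step 2.

**Step 3.** Apply Lemma 3.1 again, to the family of groups $\langle A(\mathcal C),A_\lambda\rangle$ indexed by all links. Steps 1 and 2 are its hypotheses. ∎

**Proof of Theorem A.** Since orbits are infinite, every orbit contains infinitely many columns of any castle. So it suffices to construct a castle with all heights at least $N_1$. We use the usual Rokhlin construction.

Every point lies in a level of some tower of height $N_1$. By compactness, finitely many such towers $T_1,\dots,T_s$ cover $Z$. For $i=1,\dots,s$ in turn, keep the subtower of $T_i$ formed by the columns that miss everything kept so far. Let $K$ be the clopen union of the kept levels.

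Every column of every $T_i$ meets $K$. Hence $Z\setminus K$ has a finite partition into clopen sets $D$, each with an element $g_D\in\Gamma$ such that $g_DD\subseteq K$. Split the kept towers into subtowers so that each $g_DD$ is a union of levels. For each level $L\subseteq g_DD$, adjoin $g_D^{-1}L$ as a new level of the tower containing $L$. The result is the required castle.

By Proposition 5.1, $\widetilde A(\Gamma,Z)$ is invisible, and so is its quotient $A(\Gamma,Z)$. This holds for all $p,d,b$. ∎

Put $N_2=4N_1$.

**Corollary 5.2.** *If $\Lambda$ is perfect and $N\ge N_2$, then $\Lambda^N\rtimes\mathrm{Alt}(N)$ is invisible.*

*Proof.* Let $\Gamma=\Lambda\times\mathbb Z/N$ act on $Z=\mathbb Z/N$ through its second factor. Dividing $Z$ into four towers with singleton levels, we see from Proposition 5.1 that $\widetilde A(\Gamma,Z)$ is invisible.

This group is the subgroup of $\Lambda^N\rtimes\mathrm{Alt}(N)$ generated by the $\Lambda^N$-conjugates of $\mathrm{Alt}(N)$. Write $g_i$ for $g\in\Lambda$ placed in coordinate $i$. The subgroup contains every $g_ig_j^{-1}$. For distinct $i,j,l$, it therefore contains
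$$[g_ig_j^{-1},h_ih_l^{-1}]=[g,h]_i.$$
Since $\Lambda$ is perfect, it is the whole group. ∎

## 6. Proof of Theorem C

One more application of Helly's theorem joins two invisible groups along a long chain of alternating groups.

**Lemma 6.1.** *Let $B_0,\dots,B_d$ be disjoint sets of size $N_2$. Let $G$ be generated by subgroups $L,M$ and a homomorphic image of $\mathrm{Alt}(B_0\cup\dots\cup B_d)$. Write $A[i,j]$ for the image of $\mathrm{Alt}(B_i\cup\dots\cup B_j)$, and put*
$$L_j=\langle L,A[0,j]\rangle,\qquad M_j=\langle M,A[j,d]\rangle.$$
*Suppose that all $L_j$ and $M_j$ are finitely generated and invisible, and that $L_i$ commutes with $M_j$ for $i<j$. Then $G$ is invisible.*

*Proof.* Let $D$ be generated by the groups $A[j,j]$. The following $d+2$ subgroups generate $G$:
$$\langle D,L\rangle,\qquad\langle D,A[j-1,j]\rangle\ \ (1\le j\le d),\qquad\langle D,M\rangle.$$
A nonempty proper subfamily divides $\{0,\dots,d\}$ into intervals, with $j-1$ joined to $j$ when the corresponding subgroup is present. An interval $[i,j]$ contributes the group $A[i,j]$, or $L_j$ (with $i=0$), or $M_i$ (with $j=d$). No interval receives both $L$ and $M$, since the subfamily is proper.

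These contributions are finitely generated and invisible, commute with one another, and generate the same group as the subfamily. Lemma 3.1 applies. ∎

**Proof of Theorem C.** Take $b=(d+1)B$. Alternating groups are covered by Proposition 4.1.

Let $G$ be $\mathrm{SAut}(F_n)$ or $\mathrm{EL}_n(R)$, with $n\ge3(d+1)N_2$. It is finitely generated and contains the even permutations of the basis. Group $3(d+1)N_2$ basis elements into ordered triples, and divide the triples into sets $B_0,\dots,B_d$ of size $N_2$. Permuting triples gives a homomorphism $\mathrm{Alt}(B_0\cup\dots\cup B_d)\to G$.

Let $L$ be the copy of $\mathrm{SAut}(F_3)$, respectively $\mathrm{EL}_3(R)$, on one triple in $B_0$. It is finitely generated and perfect. Each $L_j$ is a quotient of a wreath product as in Corollary 5.2, so it is invisible.

Let $M$ be the alternating group on the basis elements that occur in $B_d$ or in no triple. Conjugating its $3$-cycles shows that $M_j$ is the alternating group on the basis elements that occur in $B_j\cup\dots\cup B_d$ or in no triple. So $M_j$ is invisible, and it commutes with $L_i$ for $i<j$.

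Finally, $M_0$ consists of all even permutations of the basis, so $L$ and $M_0$ generate $G$. Lemma 6.1 applies. ∎

## 7. Proof of Theorem B

Let $\mathfrak C=\{0,1\}^{\mathbb N}$. We identify a finite binary word $a$ with the *cone* $a\mathfrak C$. Say that $v\in V$ *maps $a$ to $a'$* if $v(aw)=a'w$ for all $w\in\mathfrak C$.

We use the following standard properties of $V$; see [CFP] for background.

* Given two lists of disjoint cones of the same length, neither covering $\mathfrak C$, some element of $V$ maps the first list to the second.
* For a nonempty clopen set $W$, the subgroup $V(W)$ supported in $W$ is isomorphic to $V$. Being simple, it equals $A(V(W),W)$. So it is generated by $3$-cycles of arbitrarily small cones.

Fix $c=00$, and fix $v_0\in V$ mapping $00$ to $01$. For a group $\Lambda$, define
$$V[\Lambda]=(V*\Lambda)\big/\big\langle\!\big\langle\,[\Lambda,V(\mathfrak C\setminus c)],\ [\Lambda,v_0\Lambda v_0^{-1}]\,\big\rangle\!\big\rangle.$$

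**Lemma 7.1.** *If $\Lambda$ is finitely presented and perfect, then $V[\Lambda]$ is finitely presented and has the strong Smith property.*

*Proof.* The commutation relations need only be imposed on generators, so $V[\Lambda]$ is finitely presented.

For a proper cone $a$ and $g\in\Lambda$, put $g_a=vgv^{-1}$, where $v$ maps $c$ to $a$. By the first family of relations, this is independent of $v$. It follows that $vg_av^{-1}=g_{a'}$ whenever $v$ maps $a$ to $a'$. Let $\Lambda_a=\{g_a:g\in\Lambda\}$. By the second family, $\Lambda_a$ and $\Lambda_{a'}$ commute whenever $a,a'$ are disjoint and do not cover $\mathfrak C$.

Fix $p,d,b$. Partition $\mathfrak C$ into $(d+1)N_2$ cones, and divide them into sets $B_0,\dots,B_d$ of size $N_2$. The alternating group on these cones lies in $V$. Put $L=\Lambda_a$ for some $a\in B_0$, and put $M=V(\bigcup B_d)$.

Each $L_j$ is a quotient of a wreath product as in Corollary 5.2. Conjugating $3$-cycles of small cones shows that $M_j=V(\bigcup B_j\cup\dots\cup\bigcup B_d)$. This group is invisible by Theorem A, and it commutes with $L_i$ for $i<j$. The groups $L$ and $M_0=V$ generate $V[\Lambda]$, so Lemma 6.1 applies. ∎

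We use three published results.

1. There is a finitely presented perfect group $K$ containing every finitely presented group. Indeed, Higman [Hi] gives a finitely presented group containing them all, and every finitely presented group embeds in a finitely presented acyclic group [BDH].
2. For a finitely generated associative unital ring $R$, the group $\mathrm{EL}_3(R)$ has property (T) [EJ, Theorem 1.1].
3. If $F$ is free of finite rank and $F/N$ has property (T), then so does $F/\langle\!\langle S\rangle\!\rangle$ for some finite $S\subseteq N$ [Sh, Theorem 6.7].

**A Kazhdan group containing $K$.** Let $\mathcal L$ be the Leavitt algebra over $\mathbb F_2$. It has generators $s_0,s_1,t_0,t_1$ and relations
$$t_is_j=\delta_{ij},\qquad s_0t_0+s_1t_1=1.$$
It is nonzero, since it acts on the functions $\mathfrak C\to\mathbb F_2$ by inserting and deleting initial letters. Put $R=\mathcal L\otimes_{\mathbb F_2}\mathbb F_2[K]$. This ring is finitely generated, and $K\le R^\times$.

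For a word $a=a_1\cdots a_k$, put $s_a=s_{a_1}\cdots s_{a_k}$ and $t_a=t_{a_k}\cdots t_{a_1}$. A partition $\mathcal P$ of $\mathfrak C$ into $n\ge2$ cones gives a ring isomorphism
$$M_n(R)\to R,\qquad(x_{aa'})\mapsto\sum_{a,a'\in\mathcal P}s_ax_{aa'}t_{a'}.$$
Elementary matrices map to the elements $e_{a,a'}(x)=1+s_axt_{a'}$.

The image $\mathcal E$ of $\mathrm{EL}_n(R)$ does not depend on $\mathcal P$. To see this, split one cone $a$ into $a0$ and $a1$. For any other cone $a'\in\mathcal P$,
$$e_{ai,a'}(x)=e_{a,a'}(s_ix),\qquad e_{a',ai}(x)=e_{a',a}(xt_i).$$
The elementary matrices between $a0$ and $a1$ are commutators of these. Conversely,
$$e_{a,a'}(x)=e_{a0,a'}(t_0x)\,e_{a1,a'}(t_1x),\qquad e_{a',a}(x)=e_{a',a0}(xs_0)\,e_{a',a1}(xs_1).$$
Any two partitions have a common refinement, which proves independence. In particular $\mathcal E\cong\mathrm{EL}_3(R)$ is finitely generated, perfect and Kazhdan.

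For a cone $a$, define an injective endomorphism of $R^\times$ by
$$\theta_a(g)=1-s_at_a+s_agt_a.$$
The images of $\theta_a$ and $\theta_{a'}$ commute when $a$ and $a'$ are disjoint. For the partition $\{0,10,11\}$, we have $\theta_0(g)=\operatorname{diag}(g,1,1)$.

By Whitehead's lemma, $\operatorname{diag}(g,g^{-1},1)$ and $\operatorname{diag}(h,1,h^{-1})$ lie in $\mathrm{EL}_3(R)$. Their commutator is $\operatorname{diag}([g,h],1,1)$. Since $K$ is perfect, $\theta_0$ embeds $K$ in $\mathcal E$.

**The group $\mathcal E$ is a quotient of some $V[\Lambda]$.** If $v\in V$ maps the cones $a_i$ of one partition to the cones $a_i'$ of another, send $v$ to $\sum_is_{a_i'}t_{a_i}$. This defines a homomorphism $V\to R^\times$. Its image lies in $\mathcal E$, because $3$-cycles of cones go to even permutation matrices.

If $v$ maps $a$ to $a'$, then $vs_a=s_{a'}$ and $t_av^{-1}=t_{a'}$. Hence
$$v\theta_a(g)v^{-1}=\theta_{a'}(g).\tag{2}$$
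We have $\theta_c(e_{a,a'}(x))=e_{ca,ca'}(x)$, so $\theta_c(\mathcal E)\le\mathcal E$. For distinct $a,a'\in\{0,10,11\}$, this element is conjugate under $V$ to $e_{a,a'}(x)$. Thus $\theta_c(\mathcal E)$ and the image of $V$ generate $\mathcal E$.

Choose finitely many generators of $\mathcal E$, and for each of them one relation expressing it as a product of commutators. These data present a finitely presented perfect group $\Lambda_0$ mapping onto $\mathcal E$. Put $\Lambda=\Lambda_0*K$, which is also finitely presented and perfect. Extend the map to $\pi:\Lambda\to\mathcal E$ by using $\theta_0$ on $K$.

By (2), the maps $V\to\mathcal E$ and $\theta_c\pi:\Lambda\to\mathcal E$ respect the relations of $V[\Lambda]$. They define a surjection $V[\Lambda]\to\mathcal E$. The composite $K\to V[\Lambda]\to\mathcal E$ is the injection $\theta_c\theta_0$.

**Conclusion.** Write $V[\Lambda]=F/\langle\!\langle S_0\rangle\!\rangle$, with $F$ free of finite rank and $S_0$ finite. By Shalom's theorem, there is a finite set $S\subseteq\ker(F\to\mathcal E)$ such that $F/\langle\!\langle S\rangle\!\rangle$ has property (T). Put
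$$G=F/\langle\!\langle S_0\cup S\rangle\!\rangle.$$
This group is finitely presented and has property (T). As a quotient of $V[\Lambda]$, it has the strong Smith property. It contains $K$, because the injection $K\to\mathcal E$ factors through $G$. This proves Theorem B. ∎
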